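# Optimal rates and adaptive procedures at every distribution in convolution models

Claude

*Autonomous unpublished manuscript*

**Abstract.** A sample from an unknown law $\mu$ on the real line is observed through additive noise. Known rates for recovering $\mu$ describe either the worst member of a class or a finite mixture. We determine how accurately the distribution function can be tested and estimated at each individual $\mu$ and each point $x$, with no smoothness or tail assumption.

In a first part, the noise is any Pólya frequency density. Up to universal constants and a parametric term, the optimal accuracy equals the largest atom that can be hidden at $x$. This follows from a stable Chebyshev–Markov–Stieltjes inequality for totally positive kernels.

In a second part, we compute this quantity as a regularised Christoffel function. The formula is sharp up to constants for polynomially smooth noise. For Gaussian noise it has the exact leading constant, up to a factor $n^{o(1)}$ in the sample size. A single confidence band attains the optimal accuracy for polynomial, Gaussian and symmetric stable noise, again up to such a factor. The noise law may be entirely unknown if a sample of pure noise is available.

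**Résumé.** Nous déterminons la précision optimale de la déconvolution d'une fonction de répartition en chaque loi et en chaque point. Elle est donnée par le plus grand atome que l'on peut dissimuler en ce point, et une même bande de confiance s'y adapte pour les bruits polynomiaux, gaussiens et stables.

## 1 Introduction

### Convolution model

We observe
$$Y_j=X_j+\varepsilon_j,\qquad 1\le j\le n,$$
where all variables on the right are independent, the $X_j$ have an **arbitrary** law $\mu$, and the $\varepsilon_j$ have density $g$ with Fourier transform $\Phi^g$. The target is the distribution function $F_\mu$. Three kinds of noise are studied.

- **Pólya frequency** noise: $\det[g(y_j-t_i)]\ge0$ for all increasing finite sequences $(t_i)$ and $(y_j)$. The Gaussian, Laplace, logistic, Gumbel and integer-shape Gamma laws are examples [15].
- **Polynomially smooth** noise: $|\Phi^g(u)|\asymp(1+|u|)^{-\sigma}$ with $\sigma>1$.
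- **Exponentially smooth stable** noise: after rescaling, $\Phi^g(u)=e^{-|u|^s}$ with $0<s\le2$.

### Adaptive procedures and local rates

Minimax rates over smoothness classes go back to [5, 11]; see [7] for distribution functions. Butucea, Matias and Pouet [3] build goodness-of-fit tests which adapt to the smoothness of the signal and to an unknown stable index. Their lower bounds require the null density to have heavy tails. The use of a pure noise sample in place of a known $g$ is studied in [19].

These rates can be very pessimistic at a given law. Under Gaussian noise they are logarithmic, whereas finite mixtures are recovered at polynomial rates [6, 13, 24], even when their order is unknown [25]. The intermediate order $\exp(-c\log n/\log\log n)$ was recently found for the mass of separated regions [20]. This raises the question of which property of $\mu$ decides the rate. To our knowledge, it has not been answered beyond such special classes.

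Our first goal is to answer it for every $\mu$. The benchmark is the two-point modulus of [9], localised at the true law as in [4]. Our second goal is to attain this benchmark with one procedure. We project a confidence set for the law of the observations, an idea found in [8, 14].

### Notation, definitions, assumptions

Throughout, $L=\log n$. For a finite measure $\nu$, the measure $P_\nu=\nu*g$ has density $p_\nu$. We write $H(p,p')=\|\sqrt p-\sqrt{p'}\|_2$. For real $m\ge1$, let $B_m(\mu)$ be the set of probability measures $\nu$ with $H^2(p_\nu,p_\mu)\le1/m$. Define the **local modulus** and the **largest hidden atom** by
$$\omega_m(\mu,x)=\sup_{\nu,\nu'\in B_m(\mu)}\{F_\nu(x)-F_{\nu'}(x)\},\qquad \rho_m(\mu,x)=\sup_{\nu\in B_m(\mu)}\nu(\{x\}).$$
The arguments are often omitted. Since $H^2$ is convex, mixing with $\mu$ gives $\rho_m\ge1/(2m)$, and $\rho_m\le B\rho_{Bm}$ for $B\ge1$.

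Given a law $\mu_0$ and a function $\psi$, we test
$$H_0:\mu=\mu_0\qquad\text{against}\qquad H_1(\psi):\ |F_\mu(x)-F_{\mu_0}(x)|>\psi(x)\text{ for some }x.$$
The risk of a test is the sum of its first-type error and its largest second-type error.

**Assumption (P).** We have $\sigma>1$, and $\alpha=\sigma-1/2$ is not an integer. The function $\Phi^g$ is twice continuously differentiable, with
$$|\Phi^g(u)|\ge c(1+|u|)^{-\sigma},\qquad |(\Phi^g)^{(j)}(u)|\le C(1+|u|)^{-\sigma-j},\quad j=0,1,2.$$
The density $g$ is positive. Outside $[-1,1]$ it is smooth and $|g^{(j)}|\le Cg$ for $j\le\sigma+1$.

Examples are the Laplace law and the symmetric Gamma laws $\Phi^g(u)=(1+u^2)^{-\sigma/2}$, with $\sigma$ as above.

We call $(\mu,x)$ **$R$-centred** if $\mu([x-R,x+R])\ge1/2$. Every pair is $R$-centred for some $R$, so this notion only records how constants depend on the pair.

### Roadmap

Section 2 shows that $\rho_n$ is the optimal accuracy for Pólya frequency noise. Section 3 introduces the adaptive procedure and treats polynomial noise. Section 4 treats Gaussian and stable noise. The inequality for totally positive kernels is stated in Section 5. Proofs are in Section 6, and technical ones in the Appendix.

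## 2 Pólya frequency noise

A hidden atom is an obstruction whatever the noise.

**Proposition 1.** *For every $g$, $\mu$, $x$ and $m\ge1$, we have $\rho_m\le\omega_m$. Moreover:*

*(a) For $0\le\psi<\omega_m/2$, every test of $\mu$ against $\{\nu:|F_\nu(x)-F_\mu(x)|>\psi\}$ has risk at least $1-\sqrt{n/m}$.*

*(b) Suppose an interval covers $F_\nu(x)$ with probability at least $1-\epsilon$ under every $\nu$. Then under $\mu$ its length is at least $\omega_m$ with probability at least $1-2\epsilon-2\sqrt{n/m}$.*

Our first theorem says that, above the parametric rate, it is the only obstruction.

**Theorem 1.** *Let $g$ be a Pólya frequency density.*

*(a) For every $\mu$, $x$ and $m\ge1$,*
$$\rho_m(\mu,x)\le\omega_m(\mu,x)\le18\,\rho_m(\mu,x)+2/\sqrt m.$$

*(b) For any $\mu_0$ and $1\le m\le n$, put $\psi(x)=18\rho_m(\mu_0,x)+3/\sqrt m$. Some test of $H_0$ against $H_1(\psi)$ has risk at most $2ne^{-n/(2m)}$. If $x$ is fixed in advance, the bound is $2e^{-n/(2m)}$.*

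Thus the testing rate at a point is $\rho_n(\mu_0,x)$ for every null, up to the term $n^{-1/2}$ and constants depending only on the prescribed risk. Taking $m=n/(4L)$ handles all points at once. The parametric term is present in $\omega_n$ whenever $0<F_\mu(x)<1$, as one sees by reweighting the two sides of $x$.

## 3 Polynomially smooth noise

We first define the procedure, which is the same for all noises. Let $\hat P_n$ be the empirical law of the $Y_j$. Let $\hat G$ be the noise law if it is known, and otherwise the empirical law of $n$ pure noise observations. Put
$$d(P,Q)=\sup_{I\text{ interval}}\big|\sqrt{P(I)}-\sqrt{Q(I)}\big|,\qquad e_n=16\sqrt{L/n},$$
$$\mathcal C_n=\{\nu\text{ probability}:\ d(\nu*\hat G,\hat P_n)\le e_n/2\}.$$
The confidence band at $x$ is $[\inf_{\mathcal C_n}F_\nu(x),\ \sup_{\mathcal C_n}F_\nu(x)]$. Its midpoint is an estimator, and the test $\Delta_n^\star$ rejects $H_0$ when $\mu_0\notin\mathcal C_n$. All three are controlled by
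$$\ell_n(\mu,x)=\sup\{F_\nu(x)-F_{\nu'}(x):\ d(P_\nu,P_\mu)\le e_n,\ d(P_{\nu'},P_\mu)\le e_n\}.$$

**Proposition 2.** *For every $g$ and $\mu$, with probability at least $1-64/n^2$, the band contains $F_\mu(x)$ and has width at most $\ell_n(\mu,x)$ for all $x$. The test $\Delta_n^\star$ has risk at most $128/n^2$ against $H_1(\ell_n(\mu_0,\cdot))$.*

Under (P), define the local Christoffel function
$$\lambda^P_m(\mu,x)=\inf_{0<r\le1}\ \inf_q\Big\{\int_{[x-r,x+r]}q^2\,d\mu+\frac{r^{-\sigma-1/2}}{\sqrt m}\int_{x-r}^{x+r}q^2\,dt\Big\},$$
where $q$ ranges over real polynomials of degree at most $\alpha/2$ with $q(x)=1$.

**Theorem 2.** *Assume (P). For all $m\ge1$, $n\ge2$ and $R$-centred $(\mu,x)$,*
$$c\,\lambda^P_m\le\rho_m\le\omega_m\le C\lambda^P_m,\qquad \ell_n\le C\lambda^P_{n/\log n}.$$
*Here $C$ depends only on $g$, and $c>0$ only on $g$ and $R$.*

For $\sigma<5/2$, which includes Laplace noise, $q$ is constant. If $\mu([x-r,x+r])\asymp r^\beta$, the rate is then $n^{-\beta/(2\beta+2\sigma-1)}$. For larger $\sigma$, the zeros of $q$ can cancel clusters of mass near $x$.

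## 4 Exponentially smooth noise

### 4.1 Gaussian noise

Let $g=\varphi$ be the standard normal density, and let $\varphi_2$ be the $N(0,2)$ density. For real $n$, put
$$b_n(y)=\sqrt{p_\mu(y)/n}+1/n,$$
$$\lambda^G_n(\mu,x)=\inf\Big\{\int(u*\varphi_2)^2\,d\mu+\int u^2b_n\,dy:\ u\in\mathbb L_2(\mathbb R)\text{ real},\ u*\varphi_2(x)=1\Big\}.$$
Equivalently,
$$1/\lambda_n^G(\mu,x)=\big\langle\varphi_2(\cdot-x),\,(\Sigma_\mu+b_n)^{-1}\varphi_2(\cdot-x)\big\rangle,$$
where $\Sigma_\mu$ is the operator with kernel $(8\pi)^{-1/2}p_\mu\big(\frac{y+y'}2\big)e^{-(y-y')^2/8}$. This is a regularised Christoffel function, or inverse leverage score, of the type studied in [21]. It involves only the density of the observations.

**Theorem 3.** *There are universal constants $C$ and $n_0$ with the following property. Put $\Omega_n=\exp(CL^{9/10})$. For every real $n\ge n_0$, every law $\mu$ and every $x$,*
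$$(1-C/L)\,\lambda^G_{n\Omega_n}\le\rho_n\le\lambda^G_{n/L^6},\qquad \omega_n\le\ell_n\le\lambda^G_{n/L^6}+4e_n.$$

Apply Proposition 1(b) with $m=nL^2$. It shows that every honest interval needs length $(1-o(1))\lambda^G_{n^{1+o(1)}}$, while the band has width at most $\lambda^G_{n^{1-o(1)}}+4e_n$. The band therefore has the optimal leading constant whenever $\lambda_n^G$ is insensitive to factors $n^{o(1)}$ in $n$.

To illustrate the formula, let $\Lambda_k(x)=\min\{\int Q^2d\mu:\deg Q\le k,\ Q(x)=1\}$ be the classical Christoffel function. Let $\|Q\|$ be the sum of the absolute values of the coefficients of $Q$, and put $k_n=L/(2\log L)$.

**Corollary 1.** *Let $\mu$ be supported in $[-1,1]$, and let $|x|\le1$.*

*(a) Suppose that $\|Q\|^2\le C^{1+\deg Q}\int Q^2d\mu$ for all polynomials $Q$. Then for every $\delta\in(0,1)$,*
$$(1-o(1))\Lambda_{\lceil(1+\delta)k_n\rceil}(x)\le\lambda^G_n(\mu,x)\le(1+o(1))\Lambda_{\lfloor(1-\delta)k_n\rfloor}(x).$$

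*(b) For $\mu=\sum_{j\ge1}2^{-j}\delta_{2^{-j}}$, we have $\log\lambda^G_n(\mu,0)\sim-\sqrt{(\log2)(\log n)/2}$.*

*The same asymptotics hold for $\rho_n$, $\omega_n$ and $\ell_n$.*

By the Remez inequality, (a) applies to every $\mu$ with an absolutely continuous component. It also applies when the support $E$ is regular for the Dirichlet problem and $\sup_EQ^2\le e^{o(\deg Q)}\int Q^2d\mu$, as for the Cantor measure. In that case $\Lambda_k(x)^{1/k}\to e^{-2g_E(x)}$, where $g_E$ is the Green function of the complement of $E$ [23]. The optimal accuracy in a gap of $E$ is then
$$\exp\{-(g_E(x)+o(1))\log n/\log\log n\}.$$
This is the order found in [20] for other classes of laws, here with its constant identified. Part (b) gives a rate of yet another type.

### 4.2 Stable noise with unknown index

For $s<2$, stable densities are not Pólya frequency functions. A comparison argument shows that hidden atoms still determine the accuracy.

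**Theorem 4.** *Let $\Phi^g(u)=e^{-|u|^s}$ with $0<s<2$. Fix $R>0$ and $\delta\in(0,1)$. As $n\to\infty$, uniformly over $R$-centred $(\mu,x)$,*
$$\ell_n(\mu,x)\le(1+o(1))\,\rho_{n^{1-\delta}}(\mu,x)+Ce_n.$$

By Proposition 1, the band is again optimal up to $n^{o(1)}$ in the sample size and a nearly parametric term. With a pure noise sample it uses neither the index, nor the scale, nor the fact that the noise is stable.

**Remark 1.** We do not prove that the losses in sample size in Theorems 2–4 are necessary, and we have not optimised $\Omega_n$ or $n_0$. For $s<2$ we do not obtain a quadratic formula for $\rho_n$.

## 5 Auxiliary result: a stable Chebyshev–Markov–Stieltjes inequality

If two measures share their moments up to order $2k$, their distribution functions differ at $x$ by at most $\Lambda_k(x)$ [1, §2.5]. This classical inequality extends to finite Chebyshev systems [16, 17]. In a convolution model there are infinitely many constraints, and each holds only approximately. We need a version whose constants do not depend on their number or conditioning.

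Let $\Theta$ be a closed interval, possibly unbounded. Let $K(t,\cdot)$, $t\in\Theta$, be probability densities with respect to a $\sigma$-finite measure on $\mathbb R$. Assume that:

- all minors $\det[K(t_i,y_j)]$ with increasing arguments are nonnegative;
- $t\mapsto K(t,\cdot)$ is continuous in $\mathbb L_1$;
- the mass given by $K(t,\cdot)$ to any bounded set tends to $0$ as $|t|\to\infty$ in $\Theta$.

Here $p_\nu=\int K(t,\cdot)\,d\nu(t)$.

**Theorem 5.** *Let $\nu_1,\nu_2$ be probability measures on $\Theta$, and let $x\in\Theta$. There is a finite positive measure $\nu$ on $\Theta$ such that*
$$\min(p_{\nu_1},p_{\nu_2})\le p_\nu\le\max(p_{\nu_1},p_{\nu_2})\quad\text{a.e.},$$
$$\nu(\{x\})\ge F_{\nu_1}(x)-F_{\nu_2}(x-)-\sup_y\,(P_{\nu_1}-P_{\nu_2})((-\infty,y]).$$

For the binomial kernel and $p_{\nu_1}=p_{\nu_2}$, this is the classical bound by the maximal mass at $x$. The theorem also covers Poisson mixtures.

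## 6 Proofs

The constants $c,C$ may change from line to line. We write $p=p_\mu$ and $KT(t)=\int T(y)g(y-t)\,dy$. Put $c_m=(1+\frac1{2\sqrt m})^2\le9/4$. All lemmas are proved in the Appendix.

**Lemma 1.** *If $\nu$ is a finite positive measure with $H^2(p_\nu,p)\le B/m$, then $\nu(\{x\})\le c_m\max(1,4B)\rho_m$.*

**Lemma 2.** *Let $g$ be continuous, positive and vanishing at infinity, and let $\rho=\rho_m(\mu,x)$. There is a function $T$ with $KT\ge0$, $KT(x)\ge1$ and*
$$\int KT\,d\mu\le c_m\rho,\qquad\|T\|_{\mathbb L_2(p)}\le15\rho\sqrt m,\qquad\|T\|_\infty\le30\rho m.$$

### Proof of Theorem 5

We first treat a finite stochastic matrix $K$ all of whose minors are positive. The next lemma is a form of the oscillation of partial Laplace expansions, due to Gantmacher and Krein and refined in [10].

**Lemma 3.** *Let $c\ne0$ be a row vector with entries $c_1,\dots,c_N$ on rows $z_1<\dots<z_N$. Suppose $f=cK$ vanishes at columns $y'_1<\dots<y'_{N-1}$. Put $y'_0=-\infty$ and $y'_N=+\infty$. If $y'_{i-1}\le y_*\le y'_i$, then*
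$$c_1+\dots+c_i-\sum_{y\le y_*}f(y)$$
*lies between $0$ and $c_i$.*

*Step 1: duality.* Write $p_i=\nu_iK$. Let $\Gamma$ be the claimed lower bound for $\nu(\{x\})$; we may assume $\Gamma>0$. By linear programming duality, it suffices to show that
$$\Gamma\cdot KT(x)\le\mathcal N(T):=\sum_y\max\{T(y)p_1(y),\,T(y)p_2(y)\}\qquad\text{whenever }KT\ge0.\tag{1}$$

Both sides are linear on each orthant. So we may assume that $T$ spans an extreme ray of the intersection of an orthant with $\{KT\ge0\}$. As $\mathcal N(T)\ge\nu_1KT\ge0$, we may also assume $KT(x)=1$.

Let $y_1<\dots<y_N$ be the support of $T$. By extremality, $KT$ vanishes on at least $N-1$ rows. Choose $N-1$ of them and add $x$, obtaining rows $z_1<\dots<z_N$ with $z_i=x$. The submatrix $A=K[z,y]$ is invertible, and $T$ is the $i$th column of $A^{-1}$.

*Step 2: a majorant and a minorant.* Put $S(y)=1_{y\le y_i}$. Let $V$ be the vector supported on $\{y_1,\dots,y_N\}$ for which $K(S+V)(t)=1_{t\le x}$ at $t=z_1,\dots,z_N$. We claim that
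$$V(y)\text{ lies between }0\text{ and }T(y)\quad\text{for all }y,\tag{2}$$
$$0\le K(S+V)(t)-1_{t\le x}\le KT(t)\quad\text{for all }t.\tag{3}$$

For (2), let $c$ be the $j$th row of $A^{-1}$ and $f=cK$. Then $f(y_l)=1_{l=j}$ and $c_i=T(y_j)$. Also
$$V(y_j)=cKV=c_1+\dots+c_i-\sum_{y\le y_i}f(y).$$
Lemma 3 applies with the zeros $y_l$, $l\ne j$, and $y_*=y_i$. This gives (2).

For (3), only rows $t\notin\{z_1,\dots,z_N\}$ need proof. Choose $c$ on $\{z_1,\dots,z_N,t\}$ with $c(t)=-1$ such that $f=cK$ vanishes at $y_1,\dots,y_N$. From $cKT=0$ we get $c(x)=KT(t)$. From $cKV=0$ we get
$$K(S+V)(t)-1_{t\le x}=\sum_{z\le x}c(z)-\sum_{y\le y_i}f(y).$$
The rank of $x$ among these $N+1$ rows is $i$ or $i+1$. In both cases Lemma 3 applies with $y_*=y_i$, which gives (3).

By (3) and the interpolation at $x$, we have $K(S+V)(t)\ge1_{t\le x}$ and $K(S+V-T)(t)\le1_{t<x}$. Hence
$$F_{\nu_1}(x)-F_{\nu_2}(x-)\le\sum_yS(p_1-p_2)+\sum_y\{Vp_1+(T-V)p_2\}.$$
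By (2), the last sum is at most $\mathcal N(T)$. This proves (1).

*Step 3: limits.* A matrix with nonnegative minors is a limit of matrices with positive minors [22, Ch. 2]. Normalising rows preserves the signs of minors, and the measures $\nu$ have mass at most $2$. So the theorem holds for all finite stochastic matrices with nonnegative minors.

In general, choose finitely supported $\nu_1^k,\nu_2^k$ which preserve $F_{\nu_1}(x)$ and $F_{\nu_2}(x-)$, with $p_{\nu_i^k}\to p_{\nu_i}$ in $\mathbb L_1$. Choose nested finite partitions of $\mathbb R$ into intervals which generate the Borel sets. Integrating $K$ over the cells preserves nonnegativity of minors. The finite case gives $\nu^k$ with $\nu^k(\{x\})\ge\Gamma-o(1)$ and
$$\int_A\min(p_{\nu_1^k},p_{\nu_2^k})\le P_{\nu^k}(A)\le\int_A\max(p_{\nu_1^k},p_{\nu_2^k})$$
for every union $A$ of cells of the $k$th partition.

The upper bound and the third assumption on $K$ make $(\nu^k)$ tight. A weak limit point $\nu$ has $\nu(\{x\})\ge\Gamma$. It satisfies the limiting inequalities on a generating algebra, and hence on all Borel sets. ∎

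### Proof of Theorem 1

(a) Apply Theorem 5 to $\nu_1,\nu_2\in B_m(\mu)$. The resulting $\nu$ has $H^2(p_\nu,p)\le2/m$, so $\nu(\{x\})\le18\rho_m$ by Lemma 1. The supremum in Theorem 5 is at most $H(p_{\nu_1},p_{\nu_2})\le2/\sqrt m$. The lower bound is in Proposition 1.

(b) We use Le Cam's theorem [18, Ch. 16]. If a convex set of densities has Hellinger distance at least $m^{-1/2}$ from $p_{\mu_0}$, then some test between them has risk at most $e^{-n/(2m)}$.

Let $U(x)=\sup_{B_m(\mu_0)}F_\nu(x)$. For $1\le j\le n$, put
$$A_j=\bigcup_{x:\,U(x)<j/n}\{\nu:F_\nu(x)\ge j/n\}.$$
This is a nested union of convex sets, so it is convex. It is disjoint from $B_m(\mu_0)$.

If $F_\nu(x)>F_{\mu_0}(x)+\psi(x)$, then (a) gives $F_\nu(x)>U(x)+1/n$, so $\nu$ lies in some $A_j$. Downward deviations are covered by $n$ similar sets. Reject when one of the $2n$ tests rejects. For fixed $x$, two convex sets suffice. ∎

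### Proof of Theorem 2 (Upper bound)

Take $x=0$ and suppose $d(P_\nu,P_\mu)\le e$. For $r\le1$, put $\eta=er^{-\alpha}$. Since $d\le H$, it suffices to prove that, for every admissible $q$,
$$|F_\nu(0)-F_\mu(0)|\le\int_{[-r,r]}q^2d\mu+C\frac\eta r\int_{-r}^rq^2.\tag{4}$$
We have $\int_{-r}^rq^2\ge cr$. If $r<e^2$, then $\eta\ge1$ and (4) is trivial. Assume $r\ge e^2$.

Let $\chi$ be a fixed smooth function whose derivative has compact support, and put $\chi_r=\chi(\cdot/r)$. We claim that
$$\Big|\int\chi_r\,d(\nu-\mu)\Big|\le C\eta.\tag{5}$$
Define $\tau$ by Fourier inversion so that $K\tau=\chi_r'$. By (P), the Fourier transform of $\tau$ has $\mathbb L_1$-norm $O(r^{-\sigma-1})$, and its second derivative has $\mathbb L_1$-norm $O(r^{1-\sigma})$. Thus
$$|\tau(y)|\le Cr^{-\sigma-1}(1+|y|/r)^{-2},\qquad\Big|\int\tau\Big|=\Big|\int\chi'\Big|\le C.$$

Let $D(y)=(P_\nu-P_\mu)((-\infty,y])$. Then $|D(0)|\le2e$. Since $g$ is bounded, $|D(y)-D(0)|\le Ce\sqrt{|y|}+e^2$. The integral in (5) equals $-\int\tau D$, and (5) follows.

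Now fix a smooth $w$ with $1_{[-1/2,1/2]}\le w\le1_{[-1,1]}$, and let $k=\lfloor\alpha/2\rfloor$. Apply (5) to $t^jw(t)$ for $j\le2k$. There is then a polynomial density $v$ on $[-r,r]$, with $|v|\le C\eta/r$, having the same moments up to order $2k$ as $w_r\cdot(\nu-\mu)$. So the positive measures
$$w_r\nu+(v^-+\eta/r)1_{[-r,r]}\,dt\qquad\text{and}\qquad w_r\mu+(v^++\eta/r)1_{[-r,r]}\,dt$$
share these moments.

The classical inequality recalled in Section 5 now bounds $|\int_{t\le0}w_r\,d(\nu-\mu)|$ by the right side of (4). The remainder is bounded by (5), applied to the smooth function $(1-w)1_{t\le0}$. ∎

### Proof of Theorem 2 (Lower bound)

Take $x=0$ and $T$ from Lemma 2. By (P) and centring, $g(y-t)\le Cp(y)$ for $|t|\le1$, and $p\ge c$ on $[-3,3]$.

Split $T$ at $|y|=3$. The inner part has $\mathbb L_2(dy)$-norm at most $C\rho\sqrt m$. Its image under $K$ obeys the same bound in the Sobolev space $H^\sigma$, which embeds in $C^\alpha$. For the outer part, the derivatives of the image up to order $\lceil\alpha\rceil$ are bounded on $[-1,1]$ by $C\int|T|p$. Hence $h=KT+\rho$ is positive and
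$$h(0)\ge1,\qquad\int h\,d\mu\le C\rho,\qquad\|h\|_{C^\alpha[-1,1]}\le M:=C\rho\sqrt m.$$

**Lemma 4.** *Let $\alpha>0$ be a non-integer, and let $h>0$ satisfy $\|h\|_{C^\alpha[-1,1]}\le M$. There are $r\in(0,1]$ and a polynomial $q$ of degree at most $\alpha/2$ such that $q(0)^2=h(0)$ and $q^2\le54h\le C_\alpha Mr^\alpha$ on $[-r,r]$.*

Using $r$ and $q/q(0)$ in the definition of $\lambda_m^P$ gives $\lambda_m^P\le C\rho+CM/\sqrt m\le C\rho$. ∎

### Proof of Theorem 3 (Upper bound)

Write $b=b_n$, so that $1/n\le b\le1$. The function $p(y)e^{y^2/2}$ is a Laplace transform, hence log-convex. Sums of log-convex functions are log-convex, so $b(y)e^{y^2/4}$ is too. Therefore
$$(\log b)''\ge-1/2,\qquad|(\log b)'|\le\sqrt L.\tag{6}$$
The second bound follows from the first by a Taylor expansion with increment $2(\log b)'$, since $\log b$ has oscillation at most $L$.

*Step 1: a pointwise bound.* Suppose $d(P_\nu,P_\mu)\le e_n$. Fix $y$ and put $D(z)=\int_y^{y+z}(p_\nu-p)$. By (6) and $p\le nb^2$, we have $|D|\le CLb(y)$ on $I=[-L^{-1/2},L^{-1/2}]$.

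The function $D$ is entire and bounded by a universal constant on the unit disc. Its Taylor polynomial of degree $\lceil L\rceil$ therefore approximates it on $I$ within $C/n$. Bernstein's inequality at the centre of $I$ gives
$$|p_\nu(y)-p(y)|\le CL^{5/2}b(y).\tag{7}$$

*Step 2: squares.* Let $q=u*\varphi_2$ with $q(x)=1$, and let $Z$ be standard normal. Multiplying the two Gaussian kernels shows that $q^2=KT_u$, where $T_u(y)=\mathbb E[u(y+Z)u(y-Z)]$. By (6), $b(y)\le\sqrt{b(y+z)b(y-z)}\,e^{z^2/4}$. The Cauchy–Schwarz inequality gives
$$\int|T_u|\,b\le\mathbb E e^{Z^2/4}\int u^2b=\sqrt2\int u^2b.$$
So every finite positive measure $\nu$ satisfying (7) obeys
$$\nu(\{x\})\le\int q^2d\nu\le\int q^2d\mu+CL^{5/2}\int u^2b.$$
Since $b_{n/L^6}\ge L^3b$, we get $\nu(\{x\})\le\lambda^G_{n/L^6}$ for large $n$. As $d\le H$, this bounds $\rho_n$, and also $\omega_n\le\ell_n$.

Finally, take $\nu_1,\nu_2$ as in the definition of $\ell_n$. The measure given by Theorem 5 inherits (7), and the supremum in that theorem is at most $4e_n$. This bounds $\ell_n$. ∎

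### Proof of Theorem 3 (Lower bound)

We replace the nonnegative function of Lemma 2 by a square, in the manner of the Fejér–Riesz theorem, while controlling its growth in the complex plane. Take $x=0$, $\rho=\rho_n$ and $n$ large. Write $z=t+iv$ and put
$$a=L^{-1/10},\qquad V=4\sqrt{L/a},\qquad R=20\sqrt L/a,\qquad W(t)=\max_y\frac{e^{-(y-t)^2/2}}{b(y)}.$$
Then $1\le W\le n$. By (6), $\log W$ is $\sqrt L$-Lipschitz, and the logarithm of the maximised function has second derivative at most $-1/2$. In particular its critical point is its maximum, so
$$W(t)e^{(y-t)^2/2}=1/b(y)\qquad\text{when }t=y+(\log b)'(y).\tag{8}$$

Let $T$ be given by Lemma 2, and let $h=KT$, an entire function. On every unit interval, $\int T^2b^2\le C\rho^2$. If $y_t$ is the maximiser defining $W(t)$, then $e^{-(y-t)^2/2}/b(y)\le W(t)e^{-(y-y_t)^2/4}$. Summing over unit intervals gives
$$|h(z)|\le C\rho W(t)e^{v^2/2}.\tag{9}$$

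*Step 1: gaining decay.* Define
$$h_0(z)=\int_{\mathbb R}h(z-\zeta)\,e^{-\zeta^2/(2a)}\,\frac{\sin V\zeta}{\pi\zeta}\,d\zeta.$$
For real $z$, split the sine into two exponentials and move their contours to $\operatorname{Im}\zeta=\pm aV/2$. The residue is $h(z)$. By (9), the remaining integrals are at most $C\rho ne^{-aV^2/4}=C\rho n^{-3}$. Hence $|h_0-h|\le\rho/n^2$ on $\mathbb R$.

For complex $z$, move the whole contour to $\operatorname{Im}\zeta=\theta$. Using (9) and the Lipschitz bound on $\log W$,
$$|h_0(z)|\le C\rho Ve^{aL/2}W(t)\exp\{(v-\theta)^2/2+V|\theta|+\theta^2/(2a)\}.$$
Choose $\theta=av$ if $|v|\ge8V$; the last exponent is then at most $v^2/2-av^2/8$. Choose $\theta=0$ otherwise; in that range $a^2v^2\le CaL$. In both cases,
$$|h_0(z)|\le\rho e^{CaL}W(t)e^{v^2/2-2a^2v^2}.$$

Put $h_1(z)=(h_0(z)+2\rho/n^2)e^{-a^2z^2}$. Then $h_1(0)\ge1$, and $0<h_1\le h+3\rho/n^2$ on $\mathbb R$. Moreover
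$$|h_1(z)|\le\rho e^{CaL}W(t)e^{v^2/2-a^2|z|^2}.\tag{10}$$

*Step 2: a balanced factorisation.* By Jensen's formula and (10), $h_1$ has at most $CR^2$ zeros in the disc $\mathcal D=\{|z|<4R\}$. They form non-real conjugate pairs $w_j,\bar w_j$. On $\mathcal D$ we can write
$$h_1(z)=E(z)^2\prod_j(z-w_j)(z-\bar w_j),$$
with $E$ analytic and real on the real axis. Choose one factor from each pair according to a sign $\xi_j$, and let $q$ be $E$ times their product. Then $|q|^2=h_1$ on $\mathcal D\cap\mathbb R$, and
$$\log|q|^2=\log|h_1|+\sum_j\xi_jG_j,\qquad G_j(z)=\log\frac{|z-w_j|}{|z-\bar w_j|}.$$

By scaling, the area integral $\int_{\mathcal D}G_j^2$ is at most $CR^2$. Averaging over independent uniform signs, we find a choice with $\int_{\mathcal D}(\sum\xi_jG_j)^2\le CR^4$.

For $|z|\le3R$, apply the sub-mean value inequality to $\log|q|^2$ on the disc of centre $z$ and radius $\sqrt R$. The mean of $\sum\xi_jG_j$ is at most $CR^{3/2}$ by Cauchy–Schwarz. The logarithm of the bound (10) varies on this disc by at most $CR^{3/2}$. Both $aL$ and $R^{3/2}$ are $O(L^{9/10})$. With $\Omega=\exp(CL^{9/10})$, we obtain
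$$|q(z)|^2\le\rho\,\Omega\,W(t)e^{v^2/2-a^2|z|^2},\qquad|z|\le3R.\tag{11}$$
In particular $|q(z)|e^{-v^2/4}\le n\sqrt\rho\,e^{-a^2|z|^2/2}$.

*Step 3: returning to the real line.* Put
$$u(y)=1_{|y|\le R}\int_{-R}^Rq(y+iv)\varphi_2(v)\,dv.$$
For real $t_0$, the value $u*\varphi_2(t_0)$ is the integral of $(4\pi)^{-1}q(z)e^{-|z-t_0|^2/4}$ over the square $[-R,R]^2$.

If $|t_0|\le R/4$, the disc of centre $t_0$ and radius $3R/4$ contributes $q(t_0)(1-e^{-9R^2/64})$ by the mean value property. On the rest of the square, $|z|\ge R/2$. If $|t_0|>R/4$, every point of the square has $|z|\ge R/8$ or $|\operatorname{Re}z-t_0|\ge R/8$. So (11) gives, for all real $t_0$,
$$\big|u*\varphi_2(t_0)-q(t_0)1_{|t_0|\le R/4}\big|\le CR^2n\sqrt\rho\,e^{-a^2R^2/128}\le\sqrt\rho/n.\tag{12}$$

To bound $u(y)$, view it as an integral of $q(z)e^{(z-y)^2/4}$ along a vertical segment. Move the segment to $\operatorname{Re}z=y+(\log b)'(y)$, a shift of at most $\sqrt L$. By (8) and (11), the new segment contributes at most $2R\sqrt{\rho\Omega/b(y)}$. The two horizontal pieces contribute at most $2\sqrt L\,n\sqrt\rho\,e^{L/4-a^2R^2/2}\le\sqrt\rho$. Hence
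$$\int|u|^2b\le CR^3\Omega\rho.$$

Multiply $q$ by a unimodular constant so that $q(0)\ge1$, and replace $u$ by its real part. By (12) and Lemma 2,
$$u*\varphi_2(0)\ge1-1/n,\qquad\int(u*\varphi_2)^2d\mu\le(1+C/\sqrt n)\rho.$$
Finally $b_{n\Omega_n}\le b/\sqrt{\Omega_n}$. If the constant in $\Omega_n$ is large enough, then $\int u^2b_{n\Omega_n}\le\rho/L$. Normalising $u$ gives $\lambda^G_{n\Omega_n}\le(1+C/L)\rho$. ∎

### Proof of Theorem 4

Take $x=0$ and $\theta=\delta/10$. Let
$$\Psi(u)=\prod_{j\ge1}\big(1+u^2(cj)^{-2/s}\big).$$
Comparison with an integral shows that $c$ can be chosen so that $\log\Psi(u)\sim(1+\theta)|u|^s$. The function $1/\Psi$ is the Fourier transform of an infinite convolution $\tilde g$ of Laplace densities, which is a Pólya frequency density [15].

Let $\kappa$ have Fourier transform $e^{|u|^s}/\Psi(u)$. This transform and its product with $u$ belong to $H^\beta$ for some $\beta>1/2$. So $\kappa$ and $\kappa'$ are integrable, and $\tilde g=g*\kappa$.

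Take $\nu_1,\nu_2$ as in the definition of $\ell_n$. The distribution function of $(\nu_i-\mu)*g$ is bounded by $2e_n$. Hence both the distribution function and the density of $(\nu_i-\mu)*\tilde g$ are bounded by $Ce_n$. Theorem 5 for $\tilde g$ gives $\nu$ of mass at most $2$ with
$$\|(\nu-\mu)*\tilde g\|_\infty\le Ce_n,\qquad\nu(\{0\})\ge F_{\nu_1}(0)-F_{\nu_2}(0)-Ce_n.$$

Fix a Schwartz function $w$ with spectrum in $[-1,1]$ and $0\le w\le1=w(0)$. Put $\xi=w\cdot(\nu-\mu)$. The measure $\mu+\xi$ is positive and has the same atom at $0$ as $\nu$.

For $j\le3$, the function $t^jw(t)e^{iut}$ equals $T*\tilde g$ with $\|T\|_1\le Ce^{(1+2\theta)|u|^s}$. Indeed $\Psi$ and $\Psi'$ obey this bound on its spectrum. The Fourier transform $\hat\xi$ therefore satisfies
$$|\hat\xi^{(j)}(u)|\le C\min\{1,\,e_ne^{(1+2\theta)|u|^s}\}\le Ce_n^{1-3\theta}e^{(1-\theta)|u|^s}.$$

Let $\chi$ be a smooth compactly supported function equal to $1$ near $0$. Three integrations by parts bound the inverse transforms of $\chi\hat\xi$ and $(1-\chi)\hat\xi\Phi^g$ by $Ce_n^{1-3\theta}(1+|y|)^{-3}$. Since $g(y)\asymp(1+|y|)^{-1-s}$, it follows that $|\xi*g|\le Ce_n^{1-3\theta}g$.

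Centring gives $p\ge cg$. So for large $n$,
$$H^2(p_{\mu+\xi},p)\le\int\frac{(\xi*g)^2}p\le Ce_n^{2-6\theta}\le\frac1{4n^{1-\delta}}.$$
Lemma 1 yields $\nu(\{0\})\le(1+o(1))\rho_{n^{1-\delta}}$. ∎

## Appendix: Technical proofs

**Proof of Proposition 1.** Given $\nu\in B_m(\mu)$, mix it with a small proportion of $\mu$, so that it lies strictly inside the ball. Translation is continuous in $\mathbb L_1$, so its atom at $x$ can be moved slightly to the right without leaving the ball. This changes the distribution function at $x$ by the mass of the atom. Hence $\rho_m\le\omega_m$.

For $\nu\in B_m(\mu)$, the laws of the sample under $\nu$ and $\mu$ are within $\sqrt{n/m}$ in total variation. A pure noise sample does not change this distance. For any $w<\omega_m$, choose $\nu,\nu'$ in the ball with $F_\nu(x)-F_{\nu'}(x)>w$.

One of the two values differs from $F_\mu(x)$ by more than $w/2$, which gives (a). Under $\mu$, the interval contains both values with probability at least $1-2\epsilon-2\sqrt{n/m}$. Letting $w\uparrow\omega_m$ gives (b). ∎

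**Proof of Proposition 2.** Intervals pick out at most $4n^2$ subsets of $2n$ points. The Vapnik–Chervonenkis relative deviation inequalities [2, Theorem 5.1] therefore give
$$\mathbb P\{d(\hat P_n,P_\mu)>e\}\le32n^2\exp(-ne^2/4).$$
The same bound holds for $\hat G$ and the noise law $G$. So both distances are at most $e_n/4$ with probability at least $1-64/n^2$.

Minkowski's inequality in $\mathbb L_2(\nu)$ gives $d(\nu*\hat G,\nu*G)\le d(\hat G,G)$ for every probability $\nu$. On the above event, it follows that $\mu\in\mathcal C_n$ and that $d(P_\nu,P_\mu)\le e_n$ for all $\nu\in\mathcal C_n$. This proves the claims on the band.

If moreover $\mu_0\in\mathcal C_n$, then $d(P_\mu,P_{\mu_0})\le e_n$, so $|F_\mu-F_{\mu_0}|\le\ell_n(\mu_0,\cdot)$. This proves the claim on the test. ∎

**Proof of Lemma 1.** Suppose $B\le1/4$, and let $M$ be the mass of $\nu$. Then $|\sqrt M-1|\le1/(2\sqrt m)$. So $M\le c_m$, and $\nu/M\in B_m(\mu)$ by the triangle inequality. If $B>1/4$, apply this case to $(1-\frac1{4B})\mu+\frac1{4B}\nu$. ∎

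**Proof of Lemma 2.** Let $\mathcal R(f)=\int(f-p)^2/(f+p)$. Then $\mathcal R(f)\ge H^2(f,p)$ and $\mathcal R(f)\ge\int f-3$. Put $\kappa=10m\rho\ge5$, and maximise
$$\nu(\{x\})-\kappa\mathcal R(p_\nu)$$
over finite positive measures. Maximising sequences have bounded mass. On such sequences the functional is upper semicontinuous for vague convergence, by Fatou's lemma. So a maximiser $\nu$ exists.

Write $f=p_\nu$ and $A=\nu(\{x\})$. Comparison with $\mu$ gives $\kappa\mathcal R(f)\le A$. If $4m\mathcal R(f)>1$, Lemma 1 would give $0<A\le9m\rho\mathcal R(f)\le0.9A$. Hence $\mathcal R(f)\le1/(4m)$ and $A\le c_m\rho$.

Let $T=\kappa\{1-4p^2/(f+p)^2\}$, the derivative of $\kappa\mathcal R$ at $f$. Adding a small atom at $t$ shows that $KT(t)\ge1_{t=x}$. Rescaling $\nu$ shows that $\int Tf=A$. Since $T(f-p)\ge0$, we get $\int KT\,d\mu=\int Tp\le A$. Finally $|T|\le3\kappa|f-p|/(f+p)$, which gives both norm bounds. ∎

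**Proof of Lemma 3.** By Cramer's rule, the $c_l$ strictly alternate in sign. Put $f_i(y)=\sum_{l\le i}c_lK(z_l,y)$. We first show, for any matrix with positive minors, that
$$c_if_i(y)\ge0\qquad\text{for }y\ge y'_{i-1}.\tag{13}$$
We use induction on $i$; the case $i=1$ is clear.

For $i\ge2$, rescale the rows and the $c_l$ so that $K(z_l,y_1')=1$. Put $C_l=c_1+\dots+c_l$, so that $C_N=0$. Put $\tilde K(l,y)=K(z_{l+1},y)-K(z_l,y)$. Summation by parts gives
$$f_i(y)=C_iK(z_i,y)-\sum_{l<i}C_l\tilde K(l,y).\tag{14}$$

On the columns $y>y_1'$, each minor of $\tilde K$ with consecutive rows equals a minor of $K$ containing the column $y_1'$. By Fekete's criterion [22, Ch. 2], all minors of $\tilde K$ on these columns are positive.

By (14) with $i=N$, the vector $(C_1,\dots,C_{N-1})$ annihilates the columns $y'_2,\dots,y'_{N-1}$ of $\tilde K$. It therefore alternates, and $C_l$ has the sign of $c_l$ for $l<N$. By induction, the sum in (14) is zero or has the sign of $c_{i-1}$ for $y\ge y'_{i-1}$. This proves (13).

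Reversing rows and columns gives $c_i(f-f_{i-1})(y)\ge0$ for $y\le y'_i$, where $f_0=0$. Return now to the stochastic matrix, and put $E_i=\sum_{l\le i}c_l-\sum_{y\le y_*}f(y)$. Then
$$E_i=\sum_{y>y_*}f_i(y)-\sum_{y\le y_*}(f-f_i)(y).$$
The two sign rules give $c_iE_i\ge0$ and $c_iE_{i-1}\le0$. Since $E_i-E_{i-1}=c_i$, the lemma follows. ∎

**Proof of Lemma 4.** The scale is chosen as in the Fefferman–Phong decomposition [12]. Let
$$r_*=\max_{0\le i<\alpha}\big(|h^{(i)}(0)|/M\big)^{1/(\alpha-i)}\in(0,1],$$
and let $j$ attain the maximum. Put $r=c_\alpha r_*$. If $c_\alpha$ is small enough, Taylor's formula shows that on $J=[-2r,2r]$,
$$h\le C_\alpha Mr^\alpha,\qquad 1/2\le h^{(j)}/h^{(j)}(0)\le3/2.$$
If $j=0$, take $q=\sqrt{h(0)}$.

Otherwise $1,t,\dots,t^{j-1},h$ is a Chebyshev system on $J$, by Rolle's theorem. We use Karlin's representation theorem [16, §II.10]. It states that a strictly positive element of the span is the sum of two nonnegative elements, each having $j$ zeros. Here interior zeros count twice and endpoints once.

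Apply it to $h$, and let $h_*$ be a summand with $h_*(0)\ge h(0)/2$. Let $z_1,\dots,z_j$ be its zeros. The Hermite remainder formula gives, for a constant $A$ and points $\xi_t\in J$,
$$h_*(t)=Ah^{(j)}(\xi_t)\prod_l(t-z_l).$$
Let $q$ have simple zeros exactly at the interior $z_l$, and normalise it by $q(0)^2=h(0)$. On $[-r,r]$, the derivative and each endpoint factor vary by a factor at most $3$. Hence $q(t)^2\le27h(0)h_*(t)/h_*(0)\le54h(t)$. ∎

**Proof of Corollary 1.** We begin with two estimates.

Let $Q$ have degree $k\le L$ with $Q(x)=1$, and put $B=\|Q\|(9\sqrt L)^k$. The polynomial $u_0(y)=\mathbb EQ(y+i\sqrt2Z)$ satisfies $u_0*\varphi_2=Q$ and $|u_0(y)|\le\|Q\|(|y|+3\sqrt L)^k$. Truncating $u_0$ to $|y|\le6\sqrt L$ changes $u_0*\varphi_2$ on $[-1,1]$ by at most $B/n$. Since $b_n\le2/\sqrt n$, we get
$$\lambda^G_n\le(1+o(1))\int Q^2d\mu+LB^2/\sqrt n\qquad\text{if }B^2\le\sqrt n.\tag{15}$$
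In particular $\lambda_n^G$ is bounded.

Conversely, let $q=u*\varphi_2$ come from the minimiser defining $\lambda_n^G$. We have $1/b_n(y)\le C\sqrt n\,e^{(|y|+1)^2/4}$, so Cauchy–Schwarz gives
$$|q(z)|\le Cn^{1/4}e^{C|z|^2}.\tag{16}$$

(a) The hypothesis gives $\Lambda_k(x)\ge C^{-k-1}$, which is $n^{-o(1)}$ for $k=O(k_n)$. Apply (15) to the Christoffel minimiser of degree $\lfloor(1-\delta)k_n\rfloor$. Then $B^2\le n^{(1-\delta)/2+o(1)}$, and the upper bound follows.

By (16), the $j$th Taylor coefficient of $q$ is at most $Cn^{1/4}(C/j)^{j/2}$. Truncation at degree $\lceil(1+\delta)k_n\rceil$ thus changes $q$ on $[-1,1]$ by at most $n^{-\delta/4+o(1)}$. This gives the lower bound.

(b) Put $k_*=\sqrt{L/(2\log2)}$. For $Q(t)=\prod_{j\le k}(1-2^jt)$, we have $\int Q^2d\mu\le2^{-k}$ and $\|Q\|\le C2^{k(k+1)/2}$. With $k=\lfloor(1-\delta)k_*\rfloor$, (15) gives $\lambda_n^G\le C2^{-k}$.

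For the converse, note that $q(2^{-j})^2\le2^j\lambda_n^G$. Interpolate $q$ at $2^{-1},\dots,2^{-k}$. The Lagrange weights at $0$ are $\prod_{i\ne j}(1-2^{i-j})^{-1}$, and their absolute values have a sum bounded uniformly in $k$.

Let $k$ be the largest integer with $2^k\lambda_n^G\le c$, for a small constant $c$. The interpolant is then at most $1/2$ at $0$, while $q(0)=1$. By (16) and Cauchy's formula on $|z|=2$, the interpolation error is at most $Cn^{1/4}2^{-k(k+1)/2}$. Hence $k\le k_*+C$ and $\lambda_n^G\ge c2^{-k_*}$. Letting $\delta\to0$ proves (b).

In both parts the bounds are $n^{-o(1)}$, and they are unaffected when $n$ is replaced by $n^{1+o(1)}$. Theorem 3 and $\rho_n\le\omega_n\le\ell_n$ give the last assertion. ∎
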